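# Parallel Exact Shortest Paths Below the Shortcut Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized parallel algorithm for exact single-source shortest paths in directed graphs with polynomially bounded non-negative integer lengths. For every fixed $\kappa>0$, it uses $O(m^{1+\kappa})$ work and $O(n^{0.19})$ depth on graphs with $n$ vertices and $m$ edges. On sparse graphs, the best previous depth with almost-linear work was $n^{1/2+o(1)}$. The earlier algorithms search the graph after adding a hopset, an approach that cannot achieve depth polynomially below $n^{2/9}$.

Our algorithm adds no hopset. It uses sampled pivots to find the part of the graph on which a given search is still uncertain, and splits this part into small *threads*. It then matches the threads against a precomputed *balanced hierarchy*, in which a fixed distance function changes sharply on only a small fraction of the cells.

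## 1 Introduction

Single-source shortest paths (SSSP) can be computed sequentially in near-linear time. The parallel goal is to keep the total number of operations (the *work*) close to linear while making the parallel time (the *depth*) small. For $(1+\epsilon)$-approximate distances in undirected graphs, Andoni, Stein and Zhong [ASZ20], and independently Li [Li20], achieved near-linear work and polylogarithmic depth.

Exact distances and directed graphs have been much harder. Fineman [Fin18] gave the first near-linear work algorithm with sublinear depth for directed reachability. Jambulapati, Liu and Sidford [JLS19] lowered the depth to $n^{1/2+o(1)}$. This bound was extended to approximate distances [CFR20] and then to exact distances [RHM+23, CF23]. Recent work improves it on denser graphs [ABPS26, HLMT26], but on sparse graphs it has not moved.

**Question 1.1.** *Can exact shortest paths be computed with almost-linear work and depth polynomially below $\sqrt n$? Can the depth be smaller than the number of hops that any sparse hopset needs?*

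We answer both questions positively.

### 1.1 Our Results and Comparison to Prior Approaches

**Theorem 1.2** (Exact shortest paths, restatement of Theorem 5.6). *Fix $\kappa>0$. Given a directed graph with lengths in $\{0,1,\dots,n^{O(1)}\}$ and a source, a PRAM algorithm computes exact distances and a shortest path tree with high probability, using $O(m^{1+\kappa})$ work and $O(n^{0.19})$ depth.*

The theorem includes exact SSSP in undirected graphs. Ashvinkumar et al. [ABC+24] reduce SSSP with polynomially bounded integer lengths of either sign to $n^{o(1)}$ calls with non-negative lengths, so the same bounds hold for that problem.

**Hopsets and shortcuts.** The earlier algorithms for sparse graphs add edges that preserve distances or reachability, and then search hop by hop. On some graphs, every set of $m^{1+\epsilon}$ such edges leaves a reachable pair at $n^{2/9-O(\epsilon)}$ hops ([HXX25], as stated in [BFH+26]). Since $0.19<2/9$, no such algorithm can prove Theorem 1.2, even for reachability.

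**Dense graphs.** The best previous depth with near-linear work is $(n^\omega/m)^{1/(2\omega-2)}n^{o(1)}$ [HLMT26], where $\omega$ is the matrix multiplication exponent. Theorem 1.2 improves this for all $m\le n^{1.6}$, even if $\omega=2$. It does not improve it on the densest graphs. Polylogarithmic depth with almost-linear work remains open, and we do not claim that the exponent $0.19$ is optimal.

### 1.2 Our Techniques

By two reductions (Appendices A and B), it suffices to compute approximate distances in a DAG. We cut the topological order into blocks, preprocess all blocks in parallel, and then search them one after another. Preprocessing a block may therefore take much longer than searching it. The algorithm turns this spare time into faster searches.

**Threads.** Suppose that we know the distances from and to $K$ random pivots in a block of size $N$. For any search, they give an upper and a lower bound on the distance of each vertex. Where the bounds are far apart, short paths avoid the pivots. This lets us cover the uncertain region by sets of size $N/K$, called threads, such that a short path splits into few pieces that each stay in one thread.

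Recursing on the threads reduces the size by a factor $K$ at almost no cost in depth. However, the pivot distances take $K$ searches, so the work grows by a factor $K$. Threads also depend on the search and cannot be preprocessed.

**Balanced hierarchies.** To recover the lost work, we precompute a hierarchy of cells that a short path visits in a fixed order of about $G$ steps. The cells come from exponentially shifted distances, with weights chosen to make the associated random walk almost doubly stochastic. As a result, a fixed distance function drops sharply on only about a $1/G$ fraction of the bottom cells.

**Inner and outer cells.** Threads are defined by few distance functions, so few cells cross their boundaries. These *outer* cells are solved from scratch, and their small total size saves a factor $G$ in work. The remaining cells are *inner*: they lie inside a thread and have already been preprocessed. A thread is small, so it contains few large inner cells, and each of those can be given more time. Section 5 balances these savings against the cost of the pivots.

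**Origins of the tools.** Random pivots are central to [Fin18, JLS19, CFR20], and the pivot bounds are the landmark bounds of [GH05]. Examining blocks only when a search needs them appears in the streaming algorithm of [HLMT26]. We use the exponential shifts of [MPX13], the size estimator of [Coh97], and the proportional allocation rule of [AZM18]. The balanced walk is a fractional analogue of the chain covers of [KP22]. Lemmas 2.3 and 2.4 follow the smoothing method of [RHM+23] and the blurry ball growing of [BEL20]. Appendix B uses directed low-diameter decompositions [BNW22, ABC+24], in the spirit of the reductions in [AHW25, HJS25, HJS26].

## 2 Preliminaries

We use $\hat O(\cdot)$ to hide factors $n^{o(1)}$. Put $H=2^{\lceil\sqrt{\log n}\rceil}$, and note that $(\log n)^{O(\sqrt{\log n})}=n^{o(1)}$. Our recursion has constant depth for fixed $\kappa$, so hidden factors remain subpolynomial. We use polynomially many events that each hold with high probability (w.h.p.), and assume that they all hold.

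Sorting and prefix sums take near-linear work and polylogarithmic depth in every standard PRAM model. Lengths and labels have $O(\log n)$ bits. Random reals are truncated to inverse polynomial precision, which is negligible in all estimates below.

Until Theorem 5.5, every graph is a DAG with a given topological order and maximum degree at most $D$. We identify a vertex set $X$ with its induced subgraph. The length of an edge or path is $w(\cdot)$, and $\operatorname{dist}_X$ is the distance in $X$. A function $\varphi$ is *Lipschitz* if $\varphi(v)\le\varphi(u)+w(u,v)$ for every edge $(u,v)$.

For labels $f:X\to[0,\infty]$, let
$$f^*_X(v)=\min_u\big(f(u)+\operatorname{dist}_X(u,v)\big).$$
Missing labels are $\infty$. An *exact computation* returns $f_X^*$. An output $g$ is *sound in $X$* if $f_X^*\le g\le f$. Relaxing edges is sound, and so are compositions and pointwise minima of sound procedures on subsets of $X$.

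**Definition 2.1** (Query). Let $X$ have positive integer lengths, let $W\subseteq X$, and let $\Delta$ be a polynomially bounded power of two. A *$(\Delta,\epsilon)$-query inside $W$* receives labels $f$ on $W$. It returns labels $g$ on $W$ that are sound in $X$ and satisfy $g(v)\le f_W^*(v)+\epsilon\Delta$ whenever $f_W^*(v)\le\Delta$.

**Definition 2.2** (Costs). A procedure has *cost $(b,d)$* on a set $W$ if it uses $\hat O(Dn^b|W|)$ work and $\hat O(n^d)$ depth.

- $\mathsf E(\tau,b,d)$ means that exact computations on graphs with at most $n^\tau$ vertices have cost $(b,d)$.
- $\mathsf Q(\tau,b,d)$ refers to a fixed pair $(b_0,d_0)$. It means that for every $\epsilon=n^{-o(1)}$, a graph $X$ with at most $n^\tau$ vertices can be preprocessed at cost $(b_0,d_0)$ into an *oracle*. The oracle answers $(\Delta,\epsilon)$-queries inside $X$ at cost $(b,d)$ each, for all $\Delta$, provided that the queries are independent of its random bits.

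A query inside $X$ also answers a query inside any subset. If we need an oracle in $\hat O(1)$ adaptive rounds, we build an independent copy for each round.

A *ball query with slack $\alpha$* receives $f$ and a radius $\Delta$. It returns a set $T$ with $\{f^*\le\Delta\}\subseteq T\subseteq\{f^*\le\alpha\Delta\}$. The next lemma is proved in Appendix A.

**Lemma 2.3** (Boosting). *In any directed graph with non-negative lengths, an exact computation reduces to $\hat O(1)$ rounds of ball queries with any given slack $n^{o(1)}$. The queries of one round are on vertex-disjoint subgraphs, with new lengths in $\{1,\dots,n+1\}$ and radius $2n$. The reduction adds $\hat O(1)$ depth and $\hat O(1)$ work per vertex and edge.*

**Lemma 2.4** (Labels with a large range). *Let $\epsilon\in(0,1)$ and $n^{-O(1)}\le\delta\le M\le n^{O(1)}$. With $O(\log n)$ rounds of queries of accuracy $\Omega(\epsilon/\log n)$, we can compute sound labels with*
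$$g(v)\le f(u)+(1+\epsilon)w(P)+\delta$$
*for every $u$–$v$ path $P\subseteq W$ with $f(u)+w(P)\le M$. A round has $O(M/\delta)$ queries, inside subsets of $W$ of total size $O(|W|)$.*

*Proof.* We maintain $g(v)\le f(u)+c\,w(P)+\delta'$ for all such paths. One query gives $c=1$ and $\delta'=M$. Each round halves $\delta'$ and replaces $c$ by $c'=c+\eta$, where $\eta=\Theta(\epsilon/\log n)$ is small enough to keep $c'\le1+\epsilon$.

Let $\omega$ be a power of two in $[3\delta'/\eta,6\delta'/\eta]$, and let $g^+$ be the result of relaxing all edges once. For each multiple $\theta\in[0,M]$ of $\omega$, make a $(2\omega,\eta/24)$-query inside $W_\theta=\{v:\theta\le g(v)\le\theta+2\omega\}$ with labels $\max(g^+-\theta,0)$. Add $\theta$ to the answers and keep the smallest label of each vertex.

If $w(P)>\delta'/\eta$, the old invariant implies the new one. Otherwise, write $P=(v_0,v_1,\dots)$ and $t_j=f(u)+c'w(v_0,\dots,v_j)$. Let $i$ be the last index with $g(v_i)\le t_i$. We are done if $v_i=v$. Otherwise, all later vertices satisfy $f(u)<g(v_j)\le f(u)+\omega$. They therefore lie in the set $W_\theta$ with $\theta\le f(u)<\theta+\omega$. Since $g^+(v_{i+1})\le t_{i+1}$, this query gives $v$ a label at most $f(u)+c'w(P)+\delta'/2$. ∎

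## 3 Balanced Hierarchy

### 3.1 Covers from Exponential Shifts

Fix a graph $X$, a set of *centers* $A\subseteq X$, a unit $\rho>0$, and *prices* $p^-,p^+:A\to[0,p_{\max}]$. Put $q=p_{\max}+\log n$. Draw independent exponential variables $E_a^\pm$ of mean one, and define the *scores*
$$s^-(a,v)=p^-(a)+\ln E^-_a+\frac{\operatorname{dist}_X(a,v)}{\rho},\qquad s^+(a,v)=p^+(a)+\ln E^+_a+\frac{\operatorname{dist}_X(v,a)}{\rho}.$$

The following definitions are made for each sign, which we omit. Let $\psi(v)=\min_a s(a,v)$. W.h.p. $|\psi(v)|\le cq$ for all $v\in A$, where $c$ is a constant. A center of finite score is *near-best* for $v$ if $s(a,v)\le\psi(v)+16$.

Draw $O(\log^2n)$ sets $C\subseteq A$, each containing every center independently with probability $1/\log n$. Give the centers distinct binary names, and let
$$\psi_{C,k,j}(v)=\min\{s(a,v):a\in C,\ a_k=j\}.$$
We call $\psi$ and the $\psi_{C,k,j}$ *probes*. There are polylogarithmically many. Each is one exact computation in $X$ or its reversal. After multiplication by $\rho$, or by $-\rho$ for the sign $+$, each probe is Lipschitz.

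For an integer $|i|\le cq+1$, a vertex $v$ *fits $(i,C,a)$ with slack $\sigma$* if, for every bit position $k$,
$$\psi(v)\ge i-\sigma,\qquad \psi_{C,k,a_k}(v)\le i+\sigma,\qquad \psi_{C,k,1-a_k}(v)\ge i+15-\sigma.\tag{1}$$
An *index* consists of one triple for each sign, and $v$ fits the index if it fits both triples. The *layer* of the index is $i^+-i^-$. There are $O(q)$ layers.

**Lemma 3.1** (Cover). *The following hold w.h.p.*

1. *A vertex $v$ fits $O(\log^4n)$ indices with slack $7$. The centers $a^-,a^+$ of such an index are near-best for $v$, and $\operatorname{dist}_X(a^-,v),\operatorname{dist}_X(v,a^+)=O(q\rho)$.*
2. *Every path in $A$ of length at most $\rho$ splits into consecutive segments, each of which fits one index with slack $2$. The layers of these indices strictly increase.*

*Proof.* For slack at most $7$, the inequalities (1) force the best center in $C$ to agree with $a$ in every bit. Thus $a$ is determined by $v$, $i$ and $C$, and $i-7\le\psi(v)\le s(a,v)\le i+7$. This proves the first claim.

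For fixed $v$, the variables $e^{s(a,v)}$ are independent exponentials. Let their rates be $r_a$, with sum $r$. W.h.p. their minimum is $O(\log n)/r$, and by a Chernoff bound only $O(\log n)$ of them are $O(\log n)/r$. So $v$ has $O(\log n)$ near-best centers. W.h.p. each of them is the only near-best center of $v$ in some set $C$.

Consider a path $(v_0,v_1,\dots)$ as in the second claim and the sign $-$. Along the path, a score can increase by at most $1$. Split the path into runs on which $i=\lfloor\min_{j'\le j}\psi(v_{j'})\rfloor$ is constant. On a run we have $\psi\ge i$. The best center $a$ of its first vertex has score at most $i+2$ throughout the run. Any center that scores below $i+13$ somewhere on the run is near-best for its last vertex. Choose a set $C$ that contains $a$ and no other near-best center of that vertex. Then the whole run fits $(i,C,a)$ with slack $2$.

The values $i^-$ decrease from run to run. The symmetric argument, read backwards, gives runs with increasing $i^+$. Their common refinement proves the claim. ∎

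The proof also gives a bound that we need next:
$$\Pr[a\text{ is near-best for }v]\le\frac{e^{16}r_a}{e^{16}r_a+r-r_a}\le e^{16}\,\frac{r_a}{r}.\tag{2}$$

### 3.2 Balancing the Prices

Take $A=X$. For prices $p$, define
$$\Sigma(v)=\sum_a e^{-p(a)-\operatorname{dist}_X(v,a)/\rho},\qquad \pi(v,a)=\frac{e^{-p(a)-\operatorname{dist}_X(v,a)/\rho}}{\Sigma(v)},\qquad \operatorname{load}(a)=\sum_v\pi(v,a).$$

**Lemma 3.2** (Balanced prices). *With $\hat O(1)$ exact computations, we can find prices in $[0,2H\ln n]$ such that $\sum_a|\operatorname{load}(a)-1|\le6|X|/H$.*

*Proof.* The variable $e^{\psi^+(v)}$ is exponential with rate $\Sigma(v)$. Averaging $O(H^2\log n)$ samples therefore estimates every $\Sigma(v)$ within a factor $1\pm1/(4H)$. The same method in the opposite direction, with the logarithms of these estimates as prices, estimates every load within a factor $1\pm1/H$. These numbers need $\hat O(1)$ bits.

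Start with $p=0$. Let $B$ be the set of centers whose estimated load exceeds $1$. While the total estimated excess is above $2|X|/H$, raise the prices on $B$ by $1/H$.

The potential $\Phi=\sum_v\ln\Sigma(v)+\sum_ap(a)$ starts at no more than $|X|\ln n$. It is non-negative because $\Sigma(v)\ge e^{-p(v)}$. In an update we have $\operatorname{load}(B)-|B|\ge|X|/H$, so $\Phi$ changes by at most
$$\frac{|B|}{H}-(1-e^{-1/H})\operatorname{load}(B)\le-\frac{\operatorname{load}(B)-|B|}{H}+\frac{|X|}{2H^2}\le-\frac{|X|}{2H^2}.$$
There are thus at most $2H^2\ln n$ updates. At the end, the true total excess is at most $3|X|/H$. The loads sum to $|X|$, so the total deficit equals the total excess. ∎

### 3.3 Construction of the Hierarchy

A *test* is a Lipschitz function $\varphi$ together with an interval $[\theta,\theta']$. Its *width* is $\theta'-\theta$. A set *straddles* the test if it contains a vertex with $\varphi\le\theta$ and a vertex with $\varphi\ge\theta'$.

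**Lemma 3.3** (Balanced hierarchy). *Given $X$, a scale $\ell$ and $L=O(\sqrt{\log n})$, we can build a tree of vertex sets, called cells, with root $X$ and levels $0,\dots,L$. Each non-root cell is a subset of its parent and has one of $\Lambda=O(H\log n)$ layers. For some $Q=O(\log^4n)$:*

1. *A vertex of a cell lies in at most $Q$ of its children. Hence it lies in $\hat O(1)$ cells overall.*
2. *A path of length at most $\ell$ in a non-leaf cell splits into segments that lie in children with strictly increasing layers.*
3. *For any fixed test of width at least $H^3\ell$, the expected total size of the level-$i$ cells that straddle it is at most $(Q/H)^i|X|$.*

*The construction uses $\hat O(1)$ rounds of exact computations on cells of total size $\hat O(|X|)$.*

*Proof.* To find the children of a cell $Y$, apply Lemma 3.2 to $Y$ and to its reversal, with $\rho=\ell$. Then draw a cover of $Y$ with these prices and fresh randomness. Each index gives one child, consisting of the vertices that fit it with slack $2$. The first two properties follow from Lemma 3.1.

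The parent of a straddling cell also straddles, and $\varphi$ is Lipschitz on every cell. So it suffices to prove the third property for the children of one cell $Y$. Shift and truncate $\varphi$ so that the interval is $[0,\omega]$ and $0\le\varphi\le\omega$. By Lemma 3.2,
$$\sum_{v,a}\pi(v,a)(\varphi(v)-\varphi(a))=\sum_a\varphi(a)(1-\operatorname{load}(a))\le6\omega|Y|/H.$$

Choose $r=O(H\ell\log n)$ large enough to bound the distances in Lemma 3.1 and to ensure that $\pi(v,a)\le n^{-3}$ when $\operatorname{dist}_Y(v,a)>r$. Then $r\le\omega/H$. Since $\varphi(v)-\varphi(a)\ge-\operatorname{dist}_Y(v,a)$, the negative terms on the left total at most $2\omega|Y|/H$ in absolute value. Hence the pairs with $\varphi(v)-\varphi(a)\ge\omega/4$ have total $\pi$-weight $O(|Y|/H)$.

By (2), in expectation $O(|Y|/H)$ vertices $v$ have a near-best center $a^+$ with $\varphi(v)-\varphi(a^+)\ge\omega/4$. Symmetrically, $O(|Y|/H)$ have a near-best center $a^-$ with $\varphi(a^-)-\varphi(v)\ge\omega/4$.

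The centers of a straddling child satisfy $\varphi(a^+)\le r$ and $\varphi(a^-)\ge\omega-r$. Every vertex of that child is therefore of one of these two kinds. Each vertex lies in $O(\log^4n)$ children, which proves the bound. ∎

## 4 Threads

### 4.1 Pivot Tables

Let $|X|\le N$, and define
$$I(a,a',r)=\{v\in X:\operatorname{dist}_X(a,v)+\operatorname{dist}_X(v,a')\le r\}.$$

**Definition 4.1** (Table). A *$K$-table* for scale $\Delta$ with error $e$ consists of $O(K\log n)$ *pivots*, such that every set $I(a,a',r)$ with more than $N/K$ vertices contains a pivot. It stores upper bounds $\tilde d$ on all distances from and to the pivots. These are accurate within $e$ whenever the true distance is at most $2\Delta$.

There are polynomially many sets $I(a,a',r)$. Sampling pivots with probability $\Theta(K\log n/N)$ therefore works w.h.p. The estimates take $O(K\log n)$ non-adaptive queries in $X$ and its reversal.

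### 4.2 Reducing a Query to Threads

A *thread* is a pair of sets $Z\subseteq Z^+$. A *pass* on it at scale $\ell$ receives labels $f$ on $Z$, an accuracy $\epsilon'=n^{-o(1)}$ and a bound $M=\hat O(\ell)$. It must return labels that are sound in $W$, the set inside which we are answering a query. They must satisfy
$$g(v)\le f(u)+w(P)+\epsilon'\ell$$
for every $u$–$v$ path $P\subseteq Z$ with $w(P)\le\ell$ and $f(u)+w(P)\le M$. Passes may also be requested in the reversed graph.

**Lemma 4.2** (Threads). *Let $\epsilon=n^{-o(1)}$, and suppose we have a $K$-table of $X$ for scale $\Delta$ with error $e\le\epsilon\Delta/(20\log^2n)$. Then any $(\Delta,\epsilon)$-query inside $W\subseteq X$ can be answered with $\hat O(1)$ rounds of passes, plus $\hat O(DK|W|)$ work and $\hat O(1)$ depth. A round makes one pass on each thread of a family in $W$, at a common scale $\ell\ge1$. Each family has these properties:*

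1. *$|Z^+|\le N/K$, and each vertex lies in $O(\log^4n)$ sets $Z^+$.*
2. *There are polylogarithmically many tests on $W$, of width at least $H^3\ell$, such that every subset of $W$ that meets some $Z$ and is not contained in its $Z^+$ straddles one of them. The tests depend only on the query, the table and fresh random bits.*

*Proof.* Put $\eta=\epsilon\Delta/2$ and $\mu=\eta/\log^2n$, so that $e\le\mu/10$.

**Bounds from the pivots.** For each pivot $z$, let $y_z=\min\{2\Delta,\min_{u\in W}(f(u)+\tilde d(u,z))\}$. Define
$$\operatorname{up}(v)=\min_z\big(y_z+\tilde d(z,v)\big),\qquad \operatorname{lo}(v)=\max_z\big(y_z-\tilde d(v,z)\big),$$
both truncated to $[0,2\Delta]$. Let $\operatorname{up}^\circ$ and $\operatorname{lo}^\circ$ be the same functions with $\operatorname{dist}_X$ in place of $\tilde d$, keeping the values $y_z$. They are Lipschitz and differ from $\operatorname{up}$ and $\operatorname{lo}$ by at most $e$. The definitions give three facts:

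- If $\operatorname{up}(v)<2\Delta$, then $\operatorname{up}(v)\ge f_X^*(v)$.
- $\operatorname{lo}(v)\le f_W^*(v)+e$.
- If $I(a,a',r)$ contains a pivot, then $\operatorname{up}^\circ(a')\le\operatorname{lo}^\circ(a)+r$.

**The uncertain region.** Fix a threshold $\theta$. For $0\le k\le(\log^2n)/8$, define
$$A_k=\{v\in W:\operatorname{lo}(v)\le\theta+k\mu,\ \operatorname{up}(v)\ge\theta+3\eta/4-k\mu\}.$$
For $a,a'\in A_k$ we have $\operatorname{up}^\circ(a')-\operatorname{lo}^\circ(a)>\eta/4$. By the third fact,
$$|I(a,a',\eta/4)|\le N/K.\tag{3}$$
By the Lipschitz property, a path in $W$ of length at most $\mu/2$ with both ends in $A_k$ lies in $A_{k+1}$.

**Steps.** Let $\ell_0$ be the largest power of two not exceeding $\mu/H^4$. Put $\ell_k=\ell_0/2^k$ and $\epsilon_1=\epsilon/\log^2n$. A *$k$-step* is a procedure, sound in $W$, that propagates labels of size $\hat O(\ell_k)$ along all paths in $A_{2k}$ of length at most $\ell_k$, with additive error $\epsilon_1\ell_k$.

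A path of length $r$ splits into $O(1+r/\ell_k)$ such paths joined by single edges. Alternating that many $k$-steps with edge relaxations therefore handles paths of length $r$ in $A_{2k}$, with error $O(\epsilon_1(r+\ell_k))$.

We implement $k$-steps, in both directions, by downward induction on $k$. They are trivial when $\ell_k<1$, which holds for some $k=O(\log n)$. For smaller $k$, draw a cover of $W$ with centers $A_{2k}$, zero prices and unit $\rho=H^3\ell_k$.

We evaluate its probes on $A_{2k+1}$. Only values $O(\log n)$ matter in (1). They come from paths of length $O(\rho\log n)\le\mu/2$, which lie in $A_{2k+2}$. So $\hat O(1)$ many $(k+1)$-steps give upper estimates of the probes that are within $1$ of every value that matters.

Each index defines a thread, using the estimated probes in (1):

- $Z$ consists of the vertices of $A_{2k}$ that pass with slack $3$.
- $Z^+$ consists of the vertices of $A_{2k+1}$ that pass with slack $6$.

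Replacing estimates by true values, or conversely, costs at most one unit of slack. By Lemma 3.1, every path in $A_{2k}$ of length at most $\ell_k$ splits into $O(\log n)$ segments that each lie in one set $Z$. Hence $O(\log n)$ rounds of passes with accuracy $\Theta(\epsilon_1/\log n)$, alternating with relaxations, implement a $k$-step. Each family is built once and reused, so the total number of rounds is $\hat O(1)$.

**Properties of the threads.** Vertices of $Z^+$ truly fit the index with slack $7$. Thus $Z^+\subseteq I(a^-,a^+,O(\rho\log n))$, and the first property follows from (3) and Lemma 3.1.

For the second, let $v\in Z$ and $v'\in W\setminus Z^+$. If $v'\notin A_{2k+1}$, the pair straddles an interval of width $\mu-2e\ge\rho$ for $\operatorname{lo}^\circ$ or $\operatorname{up}^\circ$. Otherwise $v$ truly fits the index with slack $4$, while $v'$ does not fit it with slack $5$. The pair then straddles a unit interval, with integer ends of size $O(\log n)$, for some true probe. After rescaling, this is a test of width $\rho$. None of these tests depends on the outputs of passes.

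**Answering the query.** Start with $g=f$, and lower $g(v)$ to $\operatorname{up}(v)$ wherever the latter is smaller and below $2\Delta$. For $\theta=\eta/4,3\eta/8,\dots$ up to $\Delta+\eta/4$, in order, relax the edges and use $0$-steps to handle paths of length $\eta/8$ in the set $A_0$ for $\theta$.

Consider a shortest path to a vertex with $f_W^*\le\Delta$. Take its last vertex whose initial value of $g$ is at most $f_W^*+\eta$. Every later vertex has $\operatorname{up}>f_W^*+\eta$ and $\operatorname{lo}\le f_W^*+e$. Those with $f_W^*\in[\theta-\eta/4,\theta-\eta/8)$ therefore form a subpath of length at most $\eta/8$ in the set $A_0$ for $\theta$. The steps add total error $O(\epsilon_1\Delta)\le\eta$, so the final error is at most $2\eta=\epsilon\Delta$. ∎

An exact computation on $Z$ is a valid pass, which gives the following.

**Corollary 4.3** (Queries from a table). *Suppose that $\mathsf E(\tau-x,b,d)$ holds, with $b\ge x$ and $d\ge0$. Given sufficiently accurate $n^x$-tables of a graph $X$ with at most $n^\tau$ vertices, queries inside any $W\subseteq X$ have cost $(b,d)$ on $W$. These queries may be adaptive.*

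## 5 The Parallel Algorithm

### 5.1 Improving an Oracle

**Lemma 5.1** (Refinement). *Let $0\le\gamma\le x\le b$ and $\gamma\le d$. Suppose that*

1. *$\mathsf E(\tau,b_0,d_0)$ and $\mathsf Q(\tau,b_0-x,d_0)$ hold;*
2. *$\mathsf Q(\tau-x-y,\,b,\,d-y)$ holds for every $y\in[0,\gamma]$;*
3. *for every $y\in[0,\gamma]$ there is $x_y\in[0,b]$ such that $\mathsf Q(\tau-\gamma-y,\,b_0-x_y,\,d_0)$ and $\mathsf E(\tau-\gamma-y-x_y,\,b+\gamma,\,d-y)$ hold.*

*Then $\mathsf Q(\tau,b,d)$ holds.*

*Proof.* Put $N=n^\tau$, $K=n^x$ and $G=n^\gamma$. Let $Q'$ be a sufficiently large polylogarithmic factor. Let $L$ be the least integer with $Q'(Q/H)^L\le1/G$. Then $H^L$ and $\Lambda^L$ are both $\hat O(G)$.

**Preprocessing.** Build the following for all $O(\log n)$ scales and both directions:

- A $K$-table of $X$, and $O(\log n)$ independent hierarchies of depth $L$, using assumption 1. The hierarchies are independent of the table.
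- For each cell $Y$ with $|Y|\le N/K$, an oracle from assumption 2 with $y=\min\{\gamma,\log_n(N/(K|Y|))\}$. We build $\hat O(1)$ independent copies.
- For each level-$L$ cell $Y$ with $|Y|\le N/G$, an $n^{x_y}$-table from assumption 3 with $y=\min\{\gamma,\log_n(N/(G|Y|))\}$.

The cells have total size $\hat O(|X|)$ and are processed in parallel. An $n^{x'}$-table takes $\hat O(n^{x'})$ parallel queries of cost $(b_0-x',d_0)$. The preprocessing therefore has cost $(b_0,d_0)$.

**Choosing a hierarchy.** We answer a query by Lemma 4.2 with $W=X$. Consider one family of threads at scale $\ell$. Call a cell *cut* if it meets some $Z$ and is not contained in its $Z^+$.

Every cut cell straddles one of the tests of Lemma 4.2, and those tests are independent of the hierarchies. By Lemma 3.3 and Markov's inequality, each hierarchy at scale $\ell$ satisfies the following with probability at least $1/2$:
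$$\sum_{Y\text{ cut, at level }i}|Y|\le Q'(Q/H)^i|X|\qquad\text{for all }i\le L.\tag{4}$$
We can check (4) with $\hat O(|X|)$ work. We select a hierarchy that satisfies it, which exists w.h.p.

**A pass.** The *address* of a cell is the sequence of layers on its path from the root. Each thread keeps its own labels and runs Algorithm 1 without waiting for other threads. In the reversed graph, the order of layers is reversed.

> **Algorithm 1: a pass on the thread $(Z,Z^+)$.**
>
> 1. Descend from the root through the cells that meet $Z$. Stop at a cell contained in $Z^+$, and call it *inner*. Otherwise stop at level $L$, and call the cell *outer*.
> 2. Process the stopping cells in lexicographic order of their addresses. Cells with the same address are processed in parallel.
> 3. For a cell $Y$ at level $i$, apply Lemma 2.4 with range $2M$, multiplicative error $\epsilon'/2$, and additive error $\delta_i=\epsilon'\ell/(2(L+1)\Lambda^i)$.
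>    - If $Y$ is inner, apply the lemma to $Y$, using its oracles.
>    - If $Y$ is outer, apply the lemma to $Y\cap Z$, using its tables and Corollary 4.3.
> 4. After each address, relax the edges that leave the vertices just processed and end in $Z^+$.

An inner cell has at most $N/K$ vertices. An outer cell has at most $N/G$ vertices by (4). So the required oracles and tables exist.

We use a new copy of each oracle in each round of Lemma 2.4 and each round of passes. The inputs to a copy depend only on earlier rounds and on earlier addresses of the same pass. They are therefore independent of that copy.

**Correctness.** By Lemma 3.3, a path in $Z$ of length at most $\ell$ splits into segments that lie in stopping cells with increasing addresses. At most $\Lambda^i$ segments are at level $i$. The total error is at most $\epsilon'\ell/2+\sum_i\Lambda^i\delta_i=\epsilon'\ell$.

**Work.** The parent of an inner cell is cut. By (4), the inner cells at level $i$ have total size $\hat O(|X|/H^i)$. Each is inner for polylogarithmically many threads and receives $\hat O(M/\delta_i)=\hat O(H^i)$ queries from each. Their total work is $\hat O(Dn^b|X|)$.

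The sets $Y\cap Z$ with $Y$ outer have total size $\hat O(|X|/G)$, again by (4). By Lemma 2.4 and Corollary 4.3, they cost $\hat O(Dn^{b+\gamma})$ work per vertex. Their total work is also $\hat O(Dn^b|X|)$.

**Depth.** A stopping cell with parameter $y$ takes depth $\hat O(n^{d-y})$. There are $\hat O(G)$ addresses, so the cells with $y=\gamma$ and the relaxations contribute $\hat O(n^d)$.

An inner cell with $y<\gamma$ has $n^{d-y}=n^dK|Y|/N$. The inner cells of one thread have total size $\hat O(|Z^+|)=\hat O(N/K)$, so they contribute $\hat O(n^d)$ even if processed one at a time. An outer cell with $y<\gamma$ has $n^{d-y}=n^dG|Y|/N$, and the outer cells have total size at most $N/G$. They too contribute $\hat O(n^d)$. ∎

**Lemma 5.2** (Blocks). *If $0<r\le\min(\tau,b_0,d_0)$, then $\mathsf Q(\tau-r,b_0-r,d_0-r)$ implies $\mathsf E(\tau,b_0,d_0)$.*

*Proof.* By Lemma 2.3, it suffices to answer a ball query of radius $\Delta$ with slack $2$. Cut the topological order into $R=O(n^r)$ blocks of size at most $n^{\tau-r}$, and build their oracles in parallel.

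Process the blocks in order. For each, relax its incoming edges and apply Lemma 2.4 with $M=2\Delta$, $\epsilon=1/2$ and $\delta=\Delta/(2R)$. Return the vertices with label at most $2\Delta$. A path meets each block in one segment, so this answer is valid. Each block receives $\hat O(n^r)$ queries in $O(\log n)$ rounds, giving total cost $(b_0,d_0)$. ∎

### 5.2 Choosing the Parameters

Put $\alpha_1=0.189$ and $\alpha=0.1895$.

**Fact 5.3.** *Let $0<z\le1/2$, $t>0$, $\gamma_0=zt/(1-z)$ and $0\le y\le\gamma_0$. Then*
$$\frac{z(1-2z)}{1-z}+y\le\alpha_1(1+\gamma_0+y)(1+t).$$

*Proof.* Both sides are linear in $y$. At $y=0$, the left side is at most $3-2\sqrt2<\alpha_1$. At $y=\gamma_0$, put $\omega=1+t$ and $q=1+3\alpha_1-2\alpha_1\omega$. Multiplying by $1-z$ turns the claim into
$$2z^2-\omega qz+\alpha_1\omega\ge0.$$
This is clear if $q\le0$. Otherwise it suffices that $\omega q^2\le8\alpha_1$. The AM–GM inequality for $4\alpha_1\omega,q,q$ gives $\omega q^2\le2(1+3\alpha_1)^3/(27\alpha_1)$. Finally, $(1+3\alpha_1)^3<3.85<108\alpha_1^2$. ∎

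In the next lemma, a subproblem is smaller by a factor $n^s$. It must be solved with $n^h$ times less depth and $n^\lambda$ times less work per vertex. The parameter $\beta$ is an exchange rate between work and depth.

**Lemma 5.4** (One level of recursion). *For every $\kappa\in(0,1)$ there is a constant $C$ with the following property. Let $\beta\in[\kappa,3/\kappa]$, $r>0$ and $\tau_0,b_0,d_0\ge Cr$. Suppose that $\mathsf E(\tau_0-s,b_0-\lambda,d_0-h)$ holds whenever*
$$r\le s\le Cr,\qquad h\ge0,\qquad\lambda\ge-s,\qquad h+\beta\lambda\le\alpha s.\tag{5}$$
*Then $\mathsf E(\tau_0,b_0,d_0)$ holds.*

*Proof.* Put $\nu=10^{-4}/(1+\beta)$ and $\zeta_j=\alpha+j\nu$. Let $J$ be the least integer with $\zeta_J\ge1+\beta$, and put $B=(1+6/\kappa)^2$. We prove the following claim by induction on $j\le J$.

> $\mathsf Q(\tau_0-s,b_0-\lambda,d_0-h)$ holds whenever $r\le s\le B^{J-j}r$, $\ h,\lambda\ge0$, and $h+\beta\lambda\le\zeta_js$.

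The case $j=J$ and $s=h=\lambda=r$ proves the lemma by Lemma 5.2. For $j=0$, an exact computation answers each query.

Assume the claim for $\zeta=\zeta_j$, and let $h+\beta\lambda\le(\zeta+\nu)s$. We apply Lemma 5.1 with $(\tau,b,d)=(\tau_0-s,b_0-\lambda,d_0-h)$ and
$$t=\frac\zeta\beta,\qquad z=\min(\zeta,\tfrac12),\qquad x=ts,\qquad\gamma=\frac{zx-\nu s}{1-z},\qquad x_y=t(s+\gamma+y).$$
We have $t\le3/\kappa$ and $0\le\gamma\le x$. The size reductions below are at most $Bs$. All parameters are $O_\kappa(r)$, so a large enough $C$ ensures the side conditions of Lemma 5.1.

Assumption 1 holds by (5) and because $\beta x=\zeta s$. For assumption 2, the inequality $y\le\gamma$ gives $\nu s+y\le z(x+y)$. Hence
$$(h+y)+\beta\lambda\le\zeta(s+x+y),$$
and the induction hypothesis applies.

In assumption 3, the oracle exists because $\beta x_y=\zeta(s+\gamma+y)$. The exact computation has parameters
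$$s'=(s+\gamma+y)(1+t),\qquad h'=h+y,\qquad\lambda'=\lambda-\gamma\ge-s'.$$
It remains to check that $h'+\beta\lambda'\le\alpha s'$. This is homogeneous, so divide all parameters by $s$. With $\gamma_0=zt/(1-z)$, we have $0\le\gamma_0-\gamma\le2\nu$ and $\zeta-\beta\gamma_0=z(1-2z)/(1-z)$. By Fact 5.3,
$$\begin{aligned}h'+\beta\lambda'&\le\zeta-\beta\gamma_0+y+\nu(1+2\beta)\\&\le\alpha_1(1+\gamma_0+y)(1+t)+\nu(1+2\beta)\\&\le\alpha_1s'+2\nu(1+\beta)(1+t)\ \le\ \alpha s'.\end{aligned}$$
Thus (5) supplies the exact computation, and Lemma 5.1 completes the induction. ∎

### 5.3 Exact Shortest Paths

A fixed exchange rate would let some branches of the recursion run out of work. We therefore keep a small reserve of work and make it more valuable as it runs low.

**Theorem 5.5** (Acyclic graphs). *Fix $0<\kappa\le10^{-4}$. On a DAG with a given topological order and $m\ge n$, an exact computation takes $\hat O(mn^{2\kappa})$ work and $\hat O(n^{\alpha+4\kappa})$ depth, w.h.p.*

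*Proof.* Replace each vertex of large degree by a zero-length path of copies, attaching incoming edges before outgoing ones. This leaves $O(n)$ vertices and maximum degree $D=O(m/n)$. We continue to write $n$ for the number of vertices.

Define $\Psi(u)=\kappa^{-3}\max(\kappa^2-u,0)^2$. We show that for all $\tau\in[0,1]$ and $u\ge0$,
$$\mathsf E\big(\tau,\ \ \kappa(\tau+1)+u,\ \ (\alpha+2\kappa)\tau+\kappa+\Psi(u)\big).\tag{6}$$
Since $\Psi(0)=\kappa$, the case $\tau=1$ and $u=0$ is the theorem.

Let $C$ be as in Lemma 5.4, put $r=\kappa^6/C$, and use induction on $\lceil\tau/r\rceil$. For $\tau\le\kappa$, process the vertices sequentially in topological order. Otherwise, let $(\tau,b_0,d_0)$ be the triple in (6), and apply Lemma 5.4 with
$$\beta=|\Psi'(u)|+\kappa\in[\kappa,3/\kappa].$$

Take $(s,h,\lambda)$ satisfying (5). Then $s\le\kappa^6$ and $|\lambda|\le s/\kappa$. The work exponent $b_0-\lambda$ equals $\kappa(\tau-s+1)+u'$, where $u'=u-\lambda+\kappa s$.

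We first check that $u'\ge0$. If $u\le\kappa^2/2$, then $\beta\ge1/\kappa$, so $\lambda\le\kappa s$. Otherwise $\lambda\le\kappa^5\le u$.

The function $\Psi$ is non-increasing, and $\Psi'$ has Lipschitz constant $2\kappa^{-3}$. Therefore
$$\Psi(u')\le\Psi(u-\lambda)\le\Psi(u)+(\beta-\kappa)\lambda+\kappa^{-3}\lambda^2\le\Psi(u)+\beta\lambda+2\kappa s.$$
The depth exponent in (6) for $(\tau-s,u')$ is thus at most $d_0-\alpha s+\beta\lambda\le d_0-h$. The induction hypothesis supplies every subproblem required by Lemma 5.4. ∎

**Theorem 5.6** (Exact shortest paths). *For every fixed $\kappa>0$, exact distances and a shortest path tree in a directed graph with lengths in $\{0,\dots,n^{O(1)}\}$ can be computed w.h.p. with $O(m^{1+\kappa})$ work and $O(n^{0.19})$ depth.*

*Proof.* Lemmas 2.3 and B.2 reduce the distances to $\hat O(1)$ exact computations on DAGs with $\hat O(n)$ vertices and $\hat O(m)$ edges. Apply Theorem 5.5 with parameter $\min(\kappa/3,10^{-4})$. The depth is $n^{0.1899+o(1)}$.

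To obtain a tree, use the lengths $nw+1$. These are positive, and their shortest paths are also shortest for $w$. Each reached vertex other than the source chooses a tight incoming edge. ∎

## A Proof of Lemma 2.3

Represent the labels by edges from a virtual source $s$. Replace infinite labels by a number larger than every finite distance, and scale all lengths to integers. Let $R$ bound the distances from $s$. Write $B(S,r)$ for the set of vertices within distance $r$ from $S$.

Let $\sigma\ge2$ be the slack of the ball queries. Choose an integer $\lambda$ with $\log\lambda=\Theta(\sqrt{\log n\log\sigma})$. Put $\eta_k=R/\lambda^k$ and $\rho_k=\eta_k/\sigma^k$.

**Nested sets.** At stage $k$ we have nested sets $S_\theta$, for the multiples $\theta\in[0,R]$ of $\eta_k$, such that
$$S_\theta\subseteq B(s,\theta),\qquad B(S_\theta,\rho_k)\subseteq S_{\theta+\eta_k}\quad(\theta<R).$$
Initially $S_0=\{s\}$ and $S_R$ contains all vertices.

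To pass to stage $k+1$, start from each $S_\theta$ and make $\lambda-1$ successive ball queries of radius $\rho_{k+1}$, each around the preceding set. The results are the new sets between $S_\theta$ and $S_{\theta+\eta_k}$. Since $\lambda\sigma\rho_{k+1}=\rho_k\le\eta_k$, both invariants are preserved.

These queries can be run inside the disjoint sets $S_{\theta+\eta_k}\setminus S_\theta$, with entering edges represented by labels. Only nonempty differences are stored. Stop at a stage $k^*=O(\log_\lambda n)$ with $\eta_{k^*}\le n^{-4}$.

**Reweighting.** Let $g(v)$ be the least $\theta$ with $v\in S_\theta$. Then $g(s)=0$ and $g(v)\ge\operatorname{dist}(s,v)$. An edge $(u,v)$ of length at most $\rho_k$ has $g(v)\le g(u)+2\eta_k$. Using the largest such $k\le k^*$, or $g\le R$ if there is none, every edge satisfies
$$g(v)-g(u)\le c\,w(u,v)+2n^{-4},\qquad c=2\lambda\sigma^{k^*}=n^{o(1)}.$$

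Put $\phi=g/c$, and replace each length by $\max(0,w(u,v)+\phi(u)-\phi(v))$. The distance from $s$ to $v$ becomes $\operatorname{dist}(s,v)-\phi(v)$, up to $O(n^{-3})$. It is therefore at most $(1-1/c)R+O(n^{-3})$.

After $O(c\log n)$ repetitions, all distances are below $1/4$, and the accumulated error is $o(1)$. Rounding the sum of the potentials gives the exact distances.

**Integer lengths.** For a ball query of radius $\Delta$, delete edges longer than $\Delta$. Replace each length $w$ by $\lfloor nw/\Delta\rfloor+1$ and each label $f$ by $\lceil nf/\Delta\rceil$. Querying with radius $2n$ loses only a factor $2$ in the slack. ∎

## B From Acyclic Graphs to General Graphs

Given a linear order of the vertices, call an edge *backward* if it goes against the order. Paths with at most $k$ backward edges can be explored by $k+1$ exact computations on the DAG of forward edges, with relaxations in between.

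We include the proof of the following known decomposition [BNW22, ABC+24] to show which searches it needs.

**Lemma B.1** (Low-diameter decomposition). *Given $\delta$, we can compute an ordered partition in which any two vertices of a part are at distance at most $\delta$. Each edge $e$ goes to an earlier part with probability $O(w(e)\log^2n/\delta)$. The algorithm uses polylogarithmically many rounds of searches of radius at most $\delta$, with initial labels, on disjoint induced subgraphs and their reversals.*

*Proof.* Work in the current set $W$. By sampling $O(\log n)$ vertices, classify each vertex as *in-light* or *in-heavy*. The in-ball of radius $\delta/2$ has at most $0.7|W|$ vertices in the first case, and more than $|W|/2$ in the second. Classify out-balls likewise.

List the in-light vertices and give them independent exponential radii of mean $\Theta(\delta/\log n)$. W.h.p. all radii are at most $\delta/2$. The union of the first $j$ in-balls takes one search. If some such union has at least $0.1|W|$ vertices, find the first by binary search. It has at most $0.8|W|$ vertices. Place it before its complement and recurse on both. Otherwise try the same with out-balls, placing the union last.

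If both attempts fail, place the union of all in-balls first and the rest of the union of all out-balls last, and recurse on these two sets. The remaining vertices are heavy in both directions. They are within distance $\delta$ of each other and form one part.

An in-ball union reverses $(u,v)$ only if the first ball containing $v$ misses $u$. By memorylessness, this has probability $O(w(u,v)\log n/\delta)$. Out-balls are symmetric, and the recursion has depth $O(\log n)$. ∎

**Lemma B.2** (Removing cycles). *A ball query as in Lemma 2.3, on any directed graph and with slack $n^{o(1)}$, reduces to $\hat O(1)$ exact computations on DAGs with $\hat O(n)$ vertices and $\hat O(m)$ edges. Their topological orders are given.*

*Proof.* Represent the labels by a new source, and attach a new sink to each vertex. Add $1$ to the lengths of these new edges. It suffices to estimate, within a factor $n^{o(1)}$, the source-to-sink distances that are $O(n)$. Start with any linear order. We describe a transformation that reduces the number of backward edges on a path.

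**The new order.** Let $\delta_k=n^3/2^k$, for $k=0,1,\dots$ until $\delta_k<1$. At level $k$, refine every current part by Lemma B.1 with parameter $\delta_k$, after adding $\delta_k/H$ to the length of each backward edge. The searches then need at most $H$ backward edges, so they reduce to DAG computations.

The final parts are singletons and define the new order. For a polylogarithmic $Q$, an edge $e$ is reversed at level $k$ with probability at most
$$Q\left(\frac{w(e)}{\delta_k}+\frac{\mathbf 1[e\text{ is backward}]}{H}\right).\tag{7}$$

**The new graph.** Add a *hub* immediately before each part with at least two vertices. For every edge $(u,v)$, add copies from $u$ and the hubs of parts containing $u$ but not $v$, to $v$ and the hubs of parts containing $v$ but not $u$. A copy has length $w(u,v)$, plus $\delta_k$ if it enters a level-$k$ hub.

No distance between old vertices decreases, because a level-$k$ part has diameter at most $\delta_k$. If an edge is forward in the new order, so are all its copies. The numbers of vertices and edges grow by polylogarithmic factors.

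**Lifting a path.** Fix a source-to-sink path $P$, and let $\operatorname{back}(P)$ count its backward edges. Suppose an edge of $P$ is reversed at a level $k\ge1$ at which the first term of (7) is at least the second. Then mark the level-$(k-1)$ part containing that edge.

Follow $P$. On entering a maximal marked part, go to its hub and continue after the last vertex of $P$ in that part. The source and sink are singletons at every level, so this defines a path $P'$ in the new graph.

An edge causes a mark at level $k$ with probability at most $2Qw(e)/\delta_k$, and the mark adds at most $2\delta_k$ to the length. Every backward edge of $P'$ comes from a reversal that caused no mark. Summing (7) over the levels gives, for a polylogarithmic $Q'$,
$$\mathbb E\,w(P')\le Q'w(P),\qquad\mathbb E\operatorname{back}(P')\le Q'\left(\frac{\operatorname{back}(P)}{H}+\frac{w(P)}{n^3}\right).$$

Repeat the transformation $O(\sqrt{\log n})$ times. The graph grows by a factor $n^{o(1)}$. A fixed path of length $O(n)$ lifts to one with expected length $n^{o(1)}w(P)$ and at most $1/4$ backward edges in expectation.

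By Markov's inequality, with probability at least $1/2$ the lifted path has no backward edge and has length $n^{o(1)}w(P)$. Delete the backward edges and make one exact computation. The minimum over $O(\log n)$ independent repetitions gives the required estimates for all sinks w.h.p. ∎
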